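\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,enumitem}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\m}{\mathfrak m}
\newcommand{\In}{\mathfrak{In}}
\newcommand{\Ind}{\mathfrak{In.div}}
\newcommand{\Inq}{\mathfrak{In.q.div}}
\newcommand{\ins}{^{\rm i}}
\newcommand{\sub}[2]{\vskip8pt\noindent #1) {\it #2}\par\nobreak\vskip5pt}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\dv}{div}

\newtheorem{thm}{Theorem}[section]
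\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{fact}[thm]{Fact}

\title[Function fields and abelian inertia]
{Reconstruction of Function Fields from\\ abelian inertia alone\\[4pt]
{\scriptsize --- with Applications to Bogomolov's Program ---}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Pi_K$ be the maximal pro-$\ell$ abelian, or mod $\ell^n$ abelian, Galois group of a function field $K|k$ with $k$ algebraically closed, ${\rm char}\neq\ell$ and $\td(K|k)>1$. We show that the perfect closure of $K$ is functorially determined by $\Pi_K$ and one subset of it: (i)~the quasi-divisorial inertia, if $k$ has Kronecker dimension $>1$; (ii)~the divisorial inertia, if $k$ is uncountable. No commutators, Milnor $K_2$ or decomposition groups are used. Assertion~(ii) fails for every countable $k$, and (i) fails for $k=\overline\F_p$. For all $k$ we give a topological recipe which finds the divisorial inertia inside the quasi-divisorial inertia.
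\end{abstract}

\maketitle

\section{Introduction}

Throughout, $\ell$ is a fixed prime number, and $\Lambda$ is either $\Z_\ell$ or $\Z/\ell^n$ with $n>0$. All function fields $K|k$, $L|l$ have algebraically closed base fields. We consider the profinite group
\[
\Pi_K:=\Hom(K^\times,\Lambda).
\]

\noindent{\bf Hypothesis.} The fields $k$ and $l$ have characteristic $\neq\ell$.
\vskip5pt

By Kummer theory, $\Pi_K$ is the Galois group of the maximal abelian extension of $K$ which is pro-$\ell$, respectively of exponent $\ell^n$. \textsc{Bogomolov}~\cite{Bo} proposed to recover $K|k$, for $\td(K|k)>1$, from the larger pro-$\ell$ abelian-by-central Galois group $\Pi^c_K$. For $k=\overline\F_p$ this was done by \textsc{Bogomolov--Tschinkel}~\cite{BT1,BT2} and \textsc{Pop}~\cite{P3}. For arbitrary $k$, \textsc{Pop}~\cite[Theorem~1.1]{P4} recovered $K|k$ from two pieces of data, the group $\Pi^c_K$ and the set of divisorial inertia elements in $\Pi_K$, provided $\td(K|k)>2$. The recent preprints of \textsc{OpenAI}~\cite{OA1,OA2} discard the second piece. They show that for $\td(K|k)>1$ the group $\Pi^c_K$ suffices, and so does Milnor $K$-theory mod $\ell$ in degrees $\leq2$.

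Here we discard the first piece, and ask whether the \emph{abelian} group $\Pi_K$ with its inertia elements determines $K|k$. To state the answer we need some terminology.

For a valuation $v$ of $K$, with value group $vK$ and residue field $Kv$, the (minimized) inertia and decomposition groups are
\[
T_v:=\Hom(K^\times/\cO_v^\times,\Lambda)\ \subseteq\ Z_v:=\Hom(K^\times/(1+\m_v),\Lambda)\ \subseteq\ \Pi_K.
\]
Let $d:=\td(K|k)$. A \textsf{quasi prime divisor} is a valuation which is minimal, with respect to coarsening, among those with $vK/vk\cong\Z$ and $\td(Kv|kv)=d-1$. It is a \textsf{prime divisor} if it is trivial on $k$. A \textsf{prime $r$-divisor} is a composition of $r$ successive prime divisors. The \textsf{divisorial} and the \textsf{quasi-divisorial inertia} are the subsets
\[
\Ind(K)\subseteq\Inq(K)\subset\Pi_K
\]
obtained as the union of the $T_v$ over all prime divisors, respectively all quasi prime divisors. The \textsf{Kronecker dimension} $\dim(k)$ is $\td(k|\F_p)$ or $\td(k|\Q)+1$. Thus $\dim(k)>1$ excludes only the algebraic closures of finite and of global fields.

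An isomorphism $\phi:L\ins\to K\ins$ of perfect closures maps $l$ onto $k$ and induces an isomorphism $\Phi_\phi:\Pi_K\to\Pi_L$. Let $T_K\subseteq\Pi_K$ be the closed subgroup generated by $\Ind(K)$. We call an isomorphism $\Phi:\Pi_K\to\Pi_L$ \textsf{geometric} if
\[
\Phi=\epsilon\cdot\Phi_\phi\quad\text{on } T_K
\]
for some $\epsilon\in\Lambda^\times$ and some $\phi$, and $\phi$ is unique up to Frobenius twists. The quotient $\Pi_K/T_K$ is a finitely generated $\Lambda$-module, and it vanishes if $K|k$ has a simply connected smooth projective model. In general $\Ind(K)$ cannot control $\Phi$ outside $T_K$, since every automorphism which is the identity on $T_K$ preserves $\Ind(K)$.

\begin{thm}\label{main}
Let $d=\td(K|k)>1$, and let $\Phi:\Pi_K\to\Pi_L$ be an isomorphism of profinite groups. The following hold:
\begin{itemize}[leftmargin=30pt]
\item[\rm1)] If $\Phi(\Inq(K))=\Inq(L)$, then $\Phi(\Ind(K))=\Ind(L)$.
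\item[\rm2)] In each of the following cases $\Phi$ is geometric, and in particular $K\ins|k\cong L\ins|l$:
\begin{itemize}
\item[\rm i)] $\Phi(\Inq(K))=\Inq(L)$, and $\dim(k)>1$.
\item[\rm ii)] $\Phi(\Ind(K))=\Ind(L)$, and $k$ is uncountable.
\item[\rm iii)] $\Phi(\Ind(K))=\Ind(L)$, and $\Phi$ maps the pairs $T_v\subset Z_v$ of the prime $(d-1)$-divisors of $K|k$ onto those of $L|l$. Here $k$ is arbitrary, and $\Phi=\epsilon\cdot\Phi_\phi$ holds on all of $\,\Pi_K$.
\end{itemize}
\end{itemize}
\end{thm}

Cases i) and ii) are the main point. For uncountable $k$, case ii) removes $\Pi^c_K$ from Pop's theorem, and allows surfaces and finite coefficients. Case i) covers countable fields such as $\overline{\Q(t)}$ as well. By the local theory of \textsc{Pop}~\cite{P1} and \textsc{Topaz}~\cite{To}, the set $\Inq(K)$ can be read off from the data used in \cite{OA1,OA2}. So case i) says that for $\dim(k)>1$ this one set already determines the field. The next theorem shows that this is not a formal consequence of those results: over small fields, inertia carries strictly less information than $\Pi^c_K$.

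\begin{thm}\label{counter}
Let $k$ and $l$ be countable, not necessarily of the same characteristic, and let $K=k(x,y)$, $L=l(x,y)$. Then there is an isomorphism $\Phi:\Pi_K\to\Pi_L$ with $\Phi(\Ind(K))=\Ind(L)$.
\end{thm}

Hence the pair $(\Pi_K,\Ind(K))$ determines $K\ins$ for all $K|k$ with $\td(K|k)>1$ \emph{if and only if $k$ is uncountable}. Since $\Inq=\Ind$ over $\overline\F_p$, case i) fails for $\dim(k)=0$. We do not know whether case i) holds for $\dim(k)=1$, nor whether there are examples as in Theorem~\ref{counter} with $\td(K|k)>2$.

Assertion 1) comes from an explicit recipe, Proposition~\ref{recipe}, for finding $\Ind(K)$ inside $\Inq(K)$. This is the problem posed in the Introduction of \cite{P4}, and the recipe does not involve $\Pi^c_K$. As an application one gets another proof of the existence assertion of \cite{OA1}. An isomorphism which lifts to $\Pi^c_K\to\Pi^c_L$ preserves $\Inq$, hence $\Ind$ by 1), hence the pairs $T_v\subset Z_v$ of all prime $r$-divisors by \cite[Proposition~2.4]{P4}. So case iii) applies.

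The bound on supports in Lemma~\ref{hurwitz} is the Hurwitz argument of \cite{OA1,OA2}, which goes back to \cite[Proposition~6.1]{BT2}. The route from bounded supports to curve subfields, and from there to values of functions at points, follows \cite{OA2}. The arguments there use decomposition groups, so we give proofs which use inertia only. The other main ingredients, Subsections 2.C) and 2.F) and Section~3, appear to be new.

\section{Proof of Theorem~\ref{main}}

\sub{A}{On the strategy of the proof}

Until Subsection G) we take $\Lambda=\F_\ell$, except that Lemma~\ref{basic} holds for every $\Lambda$. The proof has four steps.
\begin{itemize}[leftmargin=52pt]
\item[Step 1.] The maximal-dimensional inertia groups form a topological space. The prime divisors are detected by a local connectedness property of this space. See Subsections B) and C).
\item[Step 2.] If $\Phi$ preserves $\Ind$ and is \emph{bounded}, then it matches the curve subfields of $K$ and $L$. Boundedness holds if $k$ is uncountable, or if $\Phi$ preserves the genera of the residual curves. See Subsection D).
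\item[Step 3.] Such a matching comes from a field isomorphism. See Subsection E).
\item[Step 4.] The set $\Inq(K)$ gives the balls on each residual curve, for all valuations of $k$ at once. For $\dim(k)>1$ the balls determine the genus. See Subsection F).
\end{itemize}

\sub{B}{Generalities about inertia elements}

We write $v\leq w$ if $v$ is a coarsening of $w$, and $v\wedge w$ for the finest common coarsening. Spaces of valuations carry the compact patch topology. Let $\In(K)\subset\Pi_K$ be the union of all the $T_v$. The following is standard in the local theory.

\begin{lem}\label{basic}
The following hold:
\begin{itemize}[leftmargin=30pt]
\item[\rm1)] $T_v\cap T_w=T_{v\wedge w}$. For $\sigma\in\In(K)$ there is a coarsest valuation $v_\sigma$ with $\sigma\in T_{v_\sigma}$.
\item[\rm2)] $\In(K)$ is closed, and $O_f:=\{\sigma\mid v_\sigma(f)>0\}$ is open in $\In(K)$ for all $f\in K$. In particular, $v_\sigma$ is trivial on $k$ for $\sigma$ in the closure of $\Ind(K)$.
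\item[\rm3)] If $\sigma,\tau,\sigma+\tau\in\In(K)$, then $v_\sigma$ and $v_\tau$ are comparable. Hence a finitely generated $\Lambda$-module contained in $\In(K)$ lies in $T_{v_\sigma}$ for one of its elements $\sigma$.
\end{itemize}
\end{lem}

\begin{proof}
We use the approximation theorem \cite{Ri}: values at finitely many valuations can be prescribed, provided they agree at the common coarsenings.

To 1): One has $\cO_v^\times\cO_w^\times=\cO_{v\wedge w}^\times$. So the rings $\cO_v$ with $\sigma\in T_v$ form a directed family, and their union defines $v_\sigma$.

To 2): If a net $\sigma_i$ in $\In(K)$ converges to $\sigma$, and $v$ is an accumulation point of the $v_{\sigma_i}$, then $\sigma\in T_v$. If all $v_{\sigma_i}(f)\leq0$, then $v(f)\leq0$, hence $v_\sigma(f)\leq0$.

To 3): Otherwise we may assume that $v_\sigma$ is a coarsening of neither $v_\tau$ nor $v_{\sigma+\tau}$. Let $v^*<v_\sigma$ be the finer of $v_\sigma\wedge v_\tau$ and $v_\sigma\wedge v_{\sigma+\tau}$. For a $v^*$-unit $f$ there is a $g$ with $v_\sigma(g)=v_\sigma(f)$ which is a unit at $v_\tau$ and $v_{\sigma+\tau}$. Then $\sigma(f)=\sigma(g)=0$. Thus $\sigma\in T_{v^*}$, a contradiction.
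\end{proof}

By the Abhyankar inequality, $\dim T_w\leq d$ for all $w$, with equality if and only if $wK/wk\cong\Z^d$. In that case we call $T_w$ a \textsf{chamber}, and a \textsf{$k$-chamber} if $w$ can be taken trivial on $k$.

We describe the valuations near such a $w$. Choose $x_1,\dots,x_d\in K$ whose values are a basis of $wK/wk$, and set $E:=k(x_1,\dots,x_d)$. Then $w$ is immediate over $E$. A function field over an algebraically closed field is defectless at every valuation for which the Abhyankar inequality is an equality~\cite{Ku}. Hence $w$ has local degree one in $K|E$. Choose $z\in\m_w$ with residue $1$ at all other prolongations of $w|_E$. Its characteristic polynomial $q$ over $E$ satisfies
\[
q\equiv Z(Z-1)^{[K:E]-1}\pmod{\m_w}.\leqno(*)
\]
So $z$ is a simple root of $q$, and $K=E(z)$.

A \textsf{monomial} is an element $cx^m$ with $c\in k^\times$, $m\in\Z^d$. A valuation of $E$ is \textsf{monomial} if the value of each Laurent polynomial is the least value of its terms. For a finite set $\Sigma\subset\m_w$ of monomials, let $M_\Sigma$ be the compact set of monomial valuations $\mu$ of $E$ with $\Sigma\subset\m_\mu$.

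\begin{lem}\label{chart}
Let $V\subset K^\times$ be finite. For all sufficiently large $\Sigma$ one has:
\begin{itemize}[leftmargin=30pt]
\item[\rm1)] Each $\mu\in M_\Sigma$ has a unique prolongation $\tilde\mu$ to $K$ with $z\in\m_{\tilde\mu}$. It is immediate, and depends continuously on $\mu$.
\item[\rm2)] For each $f\in V$ there is a monomial $g$ such that $f/g$ is a $\tilde\mu$-unit for all $\mu\in M_\Sigma$.
\end{itemize}
\end{lem}

\begin{proof}
The intersection of all the $M_\Sigma$ consists of refinements of $w|_E$. By compactness, $(*)$ holds modulo $\m_\mu$ for all $\mu\in M_\Sigma$ once $\Sigma$ is large. Hensel's lemma gives the unique, immediate prolongation $\tilde\mu$. The $\tilde\mu$ form a compact set, on which restriction is a continuous bijection onto $M_\Sigma$. This proves 1). If $\mu$ refines $w|_E$, then $\tilde\mu$ refines $w$ by uniqueness. So 2) follows by choosing $g$ with $f/g\in1+\m_w$ and using compactness again.
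\end{proof}

The next lemma is a case of Pop's density theorems, compare \cite{P2}. The proof below does not depend on the residue characteristic.

\begin{lem}\label{dense}
The chambers are the subspaces of maximal dimension contained in the closure of $\Inq(K)$. The same holds for the $k$-chambers and $\Ind(K)$.
\end{lem}

\begin{proof}
By Lemma~\ref{basic}, it suffices to approximate a given $0\neq\sigma\in T_w$ on a finite set $V$. Take $\Sigma$ as in Lemma~\ref{chart}, and $a\in\Z^d$ with $a_i\equiv\sigma(x_i)$ mod $\ell$. If $wk\neq0$, then the strict inequalities defining $M_\Sigma$ have a solution $\gamma\in(wk)^d$, because $wk$ is divisible. Define $\mu\in M_\Sigma$ by
\[
\mu(cx^m):=\big(w(c)+\langle\gamma,m\rangle,\ \langle a,m\rangle\big)\in wk\times\Z,
\]
ordered lexicographically. Then $\tilde\mu$ is a quasi prime divisor, and its last coordinate agrees with $\sigma$ on $V$ modulo $\ell$. If $wk=0$, choose $a$ in the open cone defined by $\Sigma$ and set $\mu(cx^m):=\langle a,m\rangle$. Then $\tilde\mu$ is a prime divisor with the same property.
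\end{proof}

\begin{lem}\label{flags}
Suppose that $\Phi$ maps the closure of $\Ind(K)$ onto that of $\Ind(L)$. Then $\td(L|l)=d$. For $1\leq r\leq d$ there are bijections $v\mapsto v'$ between the prime $r$-divisors of $K|k$ and of $L|l$, compatible with $\leq$, such that $\Phi(T_v)=T_{v'}$.
\end{lem}

\begin{proof}
By Lemma~\ref{dense}, $\Phi$ preserves $d$ and the $k$-chambers. Let $w$ be trivial on $k$ with $wK\cong\Z^d$. The intersections of $T_w$ with the $k$-chambers have the form $T_v$ with $v\leq w$. If all dimensions $1,\dots,d$ occur, then $w$ has rank $d$, so it is a prime $d$-divisor. Conversely, if $w$ is a prime $d$-divisor, then every $v\leq w$ occurs: intersect with a flag which branches off at $v$. Finally, each prime $r$-divisor $v$ equals $v_\sigma$ for some $\sigma\in T_v$, so $T_v\subseteq T_w$ is equivalent to $v\leq w$.
\end{proof}

For a prime $(d-1)$-divisor $v$, let $C_v$ be the smooth projective curve with function field $Kv$. Its points are the prime $d$-divisors refining $v$. So Lemma~\ref{flags} gives a bijection
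\[
\varphi_v:C_v(k)\to C_{v'}(l).
\]

\sub{C}{Recovering the divisorial inertia}

For a chamber $T$ and a finite set $V\subset K^\times$, let $\cN_V(T)$ be the set of chambers with the same image in $\F_\ell^V$ as $T$. These sets are the basis of a topology on the set of chambers.

\begin{definition}
A function on $\cN_V(T)$ is \textsf{admissible} if it is locally constant, and takes equal values on any two chambers with nonzero intersection. The chamber $T$ is \textsf{locally connected} if for every $V$ there is a $V_1\supseteq V$ such that all admissible functions on $\cN_V(T)$ are constant on $\cN_{V_1}(T)$.
\end{definition}

\begin{prop}\label{recipe}
Let $d>1$. A quasi prime divisor $v$ is a prime divisor if and only if $T_v=T\cap T_1$ for chambers $T,T_1$ with $T$ locally connected.
\end{prop}

\begin{proof}
{\bf Claim 1.} {\it If $w$ is a prime $d$-divisor, then $T_w$ is locally connected.}

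Given $V$, take $\Sigma$ as in Lemma~\ref{chart}. Let $M^\circ\subset M_\Sigma$ consist of the $\mu$ for which the $\mu(x_i)$ are independent modulo $\mu k$. For $\mu\in M^\circ$, the group $T_{\tilde\mu}$ is a chamber in $\cN_V(T_w)$, and it depends continuously on $\mu$. Choose $\sigma\in T_w$ with $v_\sigma=w$. By Lemma~\ref{basic},~2), there is a finite $V_1\supseteq V\cup\{x_1,\dots,x_d\}$ such that $v_\tau$ is positive on $\Sigma\cup\{z\}$ whenever $\tau\in\In(K)$ agrees with $\sigma$ on $V_1$. Then every chamber in $\cN_{V_1}(T_w)$ equals $T_{\tilde\mu}$ for some $\mu\in M^\circ$. So we must show that an admissible function $\chi$, viewed as a function of $\mu\in M^\circ$, is constant.

For a valuation $u$ of $k$, let $M^\circ_u$ be the set of $\mu\in M^\circ$ restricting to $u$. The composition of $w$ with $u$ gives a point of $M_u^\circ$ whose chamber is $T_w$. Hence it suffices to show that $\chi$ is constant on each $M^\circ_u$. This is the compact space of the orderings of $uk\oplus\Z^d$ which extend that of $uk$ and are positive on $\Sigma$. So on $M_u^\circ$ the function $\chi$ depends only on the signs of finitely many nonconstant monomials, among which we include $\Sigma$.

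Embed $uk$ in an ordered field $R$, and view $cx^m$ as the affine function $u(c)+\langle\,\cdot\,,m\rangle$ on $R^d$. Our monomials define a hyperplane arrangement, and $\chi$ becomes a function on its open cells in the convex set $\{\Sigma>0\}$. Any two of these cells are joined by a chain in which neighbors share a facet. Let $\gamma$ be a point of such a facet lying on only one of the hyperplanes. Choose a basis $e_1,\dots,e_d$ of $\Q^d$ with $e_1,\dots,e_{d-1}$ parallel to that hyperplane. The lexicographic valuations
\[
\mu_\pm(cx^m):=\big(u(c)+\langle\gamma,m\rangle,\ \langle e_1,m\rangle,\dots,\langle e_{d-1},m\rangle,\ \pm\langle e_d,m\rangle\big)
\]
lie in $M^\circ_u$ and have the signs of the two neighboring cells. Omitting the last entry gives a common coarsening $\mu_0\in M_\Sigma$. By uniqueness, $\tilde\mu_0\leq\tilde\mu_\pm$. Since $\dim T_{\tilde\mu_0}\geq d-1>0$, we get $\chi(\mu_+)=\chi(\mu_-)$. This proves Claim~1.

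\vskip4pt\noindent
{\bf Claim 2.} {\it A locally connected chamber $T$ contains a $\sigma\neq0$ with $v_\sigma$ trivial on $k$.}

Suppose not. The $v_\sigma$ with $0\neq\sigma\in T$ form a finite chain, so some $c\in k^\times$ has positive value at all of them. Choose $V$ such that $O_c$ contains all nonzero elements of all chambers in $\cN_V(T)$, and let $V_1\supseteq V$ be arbitrary. Take a finitely generated field $k_0\subset k$ containing $c$, over which $K$ and the elements of $V_1$ are defined. The ring $\Z[c]\subset k_0$ is infinite. So by Hilbert's irreducibility theorem \cite[Chapters 12, 13]{FJ}, there is a $b\in\Z[c]$ with $Z^2-Z+bc$ irreducible over $k_0$. Let $e$ and $1-e$ be its roots.

A valuation which is positive on $c$ is positive on exactly one of $e$ and $1-e$. Hence $O_c$ is the disjoint union of the open sets $O_c\cap O_e$ and $O_c\cap O_{1-e}$. The nonzero elements of a chamber in $\cN_V(T)$ have comparable valuations, so they all lie in the same part. This defines an admissible function on $\cN_V(T)$. A $k_0$-automorphism of $k$ exchanging $e$ and $1-e$ extends to an automorphism $\alpha$ of $K$ fixing $V_1$. Then $\alpha T\in\cN_{V_1}(T)$, and our function separates $T$ from $\alpha T$. This contradiction proves Claim~2.

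\vskip4pt
If $v$ is a prime divisor, apply Claim~1 to two flags which branch at $v$. Conversely, let $T_v=T\cap T_1$ with $T=T_w$ locally connected, and take $\sigma$ as in Claim~2. Both $T\cap T_1$ and $T_{v_\sigma}$ are inertia groups of coarsenings of $w$, so they are nested. As $\dim T_v=1$, we get $T_v\subseteq T_{v_\sigma}$. By the minimality in the definition of quasi prime divisors, $v=v_\tau$ for a generator $\tau$ of $T_v$. Hence $v\leq v_\sigma$ is trivial on $k$.
\end{proof}

\sub{D}{Recovering the curve subfields}

In this and the next subsection we suppose that $\Phi(\Ind(K))=\Ind(L)$. Set $H(K):=K^\times/\ell$, and define $\Theta:H(K)\to H(L)$ by $\Phi(\sigma)(\Theta f)=\sigma(f)$. Fix embedded projective normal models $X$ of $K|k$ and $Y$ of $L|l$. The \textsf{support} $|h|\subset Y$ of $h\in H(L)$ is the union of the prime Weil divisors along which $h$ has order $\not\equiv0$ mod $\ell$. Since $H^1(U,\mu_\ell)$ is finite for smooth varieties $U$, only finitely many classes have support in a given proper closed subset. Note also that $H(k(t))\to H(K)$ has finite kernel for $t\in K\setminus k$.

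We call $\Phi$ \textsf{bounded} if for each $t\in K\setminus k$ the degree of $|\Theta(t-a)|$ is bounded on some infinite set of $a\in k$, and the same holds for $\Phi^{-1}$.

\begin{lem}\label{hurwitz}
$\Phi$ is bounded if $k$ is uncountable. It is also bounded if $C_v$ and $C_{v'}$ have the same genus for all prime $(d-1)$-divisors $v$.
\end{lem}

\begin{proof}
The bijections $\varphi_v$ show that $|k|=|l|$, so the first assertion is the pigeonhole principle.

For the second, set $h_a:=\Theta(t-a)$. Fix $a_1,\dots,a_5$ such that the quotients $h_{a_i}/h_{a_j}$, $i\neq j$, have nonempty support, and set $n_i:=\deg|h_{a_i}|$. Given $a$, choose a complete intersection curve in $Y$ which is general with respect to $h_a$, the $h_{a_i}$ and these quotients. Its genus $g$ does not depend on $a$, and it equals $C_{v'}$ for some prime $(d-1)$-divisor $v'$. For each of our classes $h$, the number of points of $C_{v'}$ whose chamber does not kill $h$ is $\deg|h|$. This number is the same for $\Theta^{-1}h$ on $C_v$.

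If $v$ were nontrivial on $k(t)$, then some $(t-a_i)/(t-a_j)$ would have a nonzero constant residue, so its number would be $0$. Hence $t$ defines a finite map $C_v\to\PP^1$, say of separable degree $e$. At most $n_i$ points over $a_i$ have ramification index prime to $\ell$, so there are at most $n_i+e/2$ points over $a_i$. The Hurwitz formula gives $2g-2\geq-2e+\sum_i(e/2-n_i)$. Therefore $\deg|h_a|\leq2e\leq8g+4\sum_in_i$. The argument for $\Phi^{-1}$ is the same.
\end{proof}

A \textsf{curve subfield} is a relatively algebraically closed $F\subset K$ with $\td(F|k)=1$. Let $C_F$ be its smooth projective model, and note that $H(F)\subset H(K)$. A prime divisor is \textsf{$F$-horizontal} if it is trivial on $F$, and \textsf{$F$-vertical} otherwise. The horizontal prime divisors determine $F$, because distinct curve subfields are algebraically independent. We say that $\sigma\in\Pi_K$ \textsf{lies over} $P\in C_F(k)$ if $\sigma|_{F^\times}$ is a nonzero multiple of $\ord_P$. If $v_\sigma$ is trivial on $k$, then $\sigma$ either kills $F^\times$ or lies over a unique point.

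\begin{lem}\label{vertical}
$H(F)$ has finite codimension in the space of classes with $F$-vertical support.
\end{lem}

\begin{proof}
Since $\td(F|k)=1$, the extension $K|F$ is regular. So there is a smooth open $U\subset X$ which maps with integral fibers onto an affine open subset of $C_F$. The Picard group of the latter is divisible. Hence modulo $H(F)$, a class with vertical support has support in $X\setminus U$.
\end{proof}

An \textsf{almost bijection} between two sets is a bijection between cofinite subsets of them.

\begin{prop}\label{pencils}
Let $\Phi$ be bounded. For every curve subfield $F\subset K$ there is a curve subfield $F'\subset L$ such that:
\begin{itemize}[leftmargin=30pt]
\item[\rm1)] A prime divisor $v$ is $F$-horizontal if and only if $v'$ is $F'$-horizontal.
\item[\rm2)] There is an almost bijection $\varphi_F:C_F(k)\to C_{F'}(l)$ with the following property. For $P$ in its domain and $\sigma$ in the closure of $\Ind(K)$, the element $\sigma$ lies over $P$ if and only if $\Phi(\sigma)$ lies over $\varphi_F(P)$.
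\end{itemize}
The map $F\mapsto F'$ is a bijection between the curve subfields of $K$ and of $L$.
\end{prop}

\begin{proof}
{\bf Claim.} {\it There is an $F'$ such that $W:=H(F)\cap\Theta^{-1}H(F')$ is infinite.}

Take $t\in F\setminus k$ and set $h_a:=\Theta(t-a)$. Let $Y^\circ$ be the smooth locus of $Y\setminus|h_0|$. For $a\neq0$, let $A_a$ be the smooth locus of $|h_a|\cap Y^\circ$. It is nonempty for almost all $a$. \emph{The sets $A_a$ are pairwise disjoint.} Indeed, blowing up a point of $A_a\cap A_b$ gives a prime divisor whose value mod $\ell$ is nonzero on $h_a$ and $h_b$, and zero on $h_0$. For $a\ne b$, no prime divisor of $K|k$ behaves in this way on $t-a$, $t-b$ and $t$.

By boundedness, for infinitely many $a$ the closure of $A_a$ has a fixed number $m$ of components, of bounded degree. These $m$-tuples are points of a product of Hilbert schemes of finite type. So infinitely many of them form a dense subset of an irreducible locally closed subvariety $S$. After shrinking $S$, we have irreducible families $\cD_j\subset S\times Y$, $1\leq j\leq m$, of prime Weil divisors $D_{s,j}$, and each family dominates $Y$. Let $\cD_j^\circ\subset\cD_j$ be the dense open set of the $(s,y)$ such that $y\in Y^\circ$ is a smooth point of $D_{s,j}$ and lies on no other $D_{s,i}$. Choose a dense open $Y_1\subset Y$ over which all the $\cD^\circ_j$ are faithfully flat.

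Every irreducible component $Z$ of $\cD_i^\circ\times_{Y_1}\cD_j^\circ$ has dimension $2\dim S+d-2$. Its image in $S\times S$ is constructible, and misses the dense set of pairs coming from $a\neq b$. So $Z$ does not dominate $S\times S$, and all nonempty fibers have dimension $\geq d-1$. This means that $D_{s,i}=D_{s',j}$ for all $(s,s',y)\in Z$. Thus for $y\in Y_1$, all the $D_{s,j}$ with $(s,y)\in\cD_j^\circ$ are one and the same divisor $\pi(y)$.

The map $\pi$ to the Hilbert scheme has constructible graph. After shrinking $Y_1$ and composing with a power of Frobenius, it is a morphism. It is nonconstant with fibers of dimension $d-1$, so it defines a curve subfield $F'\subset L$. For general $s$, all the $D_{s,j}$ are $F'$-vertical. Hence for infinitely many $a$, the horizontal components of $|h_a|$ lie in $|h_0|$. In the span of these $h_a$, the classes with vertical support have finite codimension. The Claim now follows from Lemma~\ref{vertical}.

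\vskip4pt
To 1): Restrict to $W$ the groups $T_w$ of all prime $d$-divisors $w\geq v$, and consider the span of the restrictions. If $v$ is vertical, the span has dimension $\leq1$. If $v$ is horizontal, refine it to a prime $(d-1)$-divisor $v_1$ trivial on $F$. Almost all ramification indices of $C_{v_1}\to C_F$ are prime to $\ell$, so the span contains $\ord_P|_W$ for almost all $P$. Only finitely many classes of $H(F)$ are killed by all of these $\ord_P$, so the span is infinite. The same criterion holds for $F'$ and $\Theta W$. This proves 1), and by symmetry the last assertion.

To 2): By 1), the classes in $\Theta H(F)$ have $F'$-vertical support. So $W$ has finite codimension in $H(F)$ by Lemma~\ref{vertical}, and likewise $\Theta W$ in $H(F')$. The $\ord_P$ are linearly independent on $H(F)$, and only finitely many linear forms on $H(F)$ kill $W$. Hence for almost all $P$, the form $\ord_P|_W$ is nonzero, and its line contains no nonzero $\ord_Q|_W$ with $Q\ne P$. For such $P$, the element $\sigma$ lies over $P$ if and only if $\sigma|_W$ generates this line. The same holds for $F'$. On both sides, almost every point has a divisorial inertia element over it. So $\Phi$ matches the two families of lines up to finitely many, and this defines $\varphi_F$.
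\end{proof}

\sub{E}{Recovering the field}

Let $C$ be a smooth projective curve over $l$, and $\varphi:k\to C(l)$ an almost bijection. A \textsf{coordinate} for $\varphi$ is a pair $(\iota,s)$, where $\iota:k\to l$ is a field isomorphism and $s\in l(C)\ins$ satisfies
\[
l(s)\ins=l(C)\ins,\qquad s(\varphi(a))=\iota(a)\ \text{ for almost all } a.
\]
A coordinate is unique up to a simultaneous Frobenius twist. Indeed, after a twist, two choices of $s$ differ by a M\"obius transformation which agrees almost everywhere with a field automorphism. It is then additive and multiplicative, hence the identity.

Let $\Aff(k)$ be the group of maps $a\mapsto\lambda a+\mu$ with $\lambda\ne0$, and let $\Gamma_g\subset k^2$ be the graph of $g\in\Aff(k)$. The following lemma holds in all characteristics.

\begin{lem}\label{affine}
Let $\varphi_i:k\to C_i(l)$, $i=1,2$, be almost bijections, and $\Delta\subset k^2$ a curve outside which $\varphi_1\times\varphi_2$ is defined. Suppose that $(\varphi_1\times\varphi_2)(\Gamma_g\setminus\Delta)$ is a cofinite subset of an irreducible closed curve whenever $\Gamma_g\not\subset\Delta$. Then $\varphi_1$ and $\varphi_2$ have coordinates with the same $\iota$.
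\end{lem}

\begin{proof}
Composing $\varphi_2$ with an affine map, we may assume that $\Gamma_1\not\subset\Delta$. Let $\Gamma_g\not\subset\Delta$. Both projections of the curve attached to $g$ are generically injective. So it is the graph of a bijection $g':C_1(l)\to C_2(l)$ given by an $l$-isomorphism of the perfect closures, and
\[
g'(\varphi_1(a))=\varphi_2(ga)\quad\text{for all } (a,ga)\notin\Delta.\leqno(\dag)
\]
Thus $\varphi_1g\varphi_1^{-1}$ agrees almost everywhere with $\rho(g):=(1')^{-1}g'$. The $g$ for which $\varphi_1g\varphi_1^{-1}$ is given almost everywhere by an $l$-automorphism of $l(C_1)\ins$ form a cofinite subgroup of $\Aff(k)$, hence the whole group. So $\rho$ extends to an injective homomorphism on $\Aff(k)$.

The group $\Aff(k)$ is generated by its point stabilizers, which are divisible. So it has no nontrivial homomorphism to $\Z$ or to a finite group. Hence no Frobenius twist occurs in $\rho(g)$, and the image of $\rho$ has connected Zariski closure in $\Aut(C_1)$. This closure is solvable and not abelian. Thus $C_1=\PP^1$, and for a suitable parameter $s$ the image lies in $\Aff(l)$. Translations are commutators, so they map to translations. The stabilizer of $0$ maps to an abelian group acting nontrivially on translations, which therefore has a fixed point in $l$. Normalize $s$ so that this point is $0$ and the translation by $1$ maps to the translation by $1$. Then $\rho$ applies one additive and multiplicative map $\iota:k\to l$ to the coefficients.

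Let $(a,a)\notin\Delta$, and let $g\neq1$ fix $a$. By $(\dag)$, $\rho(g)$ fixes $\varphi_1(a)$, so $s(\varphi_1(a))\in\{\iota(a),\infty\}$. Hence $s\circ\varphi_1=\iota$ almost everywhere. The subfield $\iota(k)$ is cofinite, so it is $l$. Finally, $(\iota,s\circ(1')^{-1})$ is a coordinate for $\varphi_2$.
\end{proof}

\begin{prop}\label{field}
If $\Phi$ is bounded, then the bijection $v\mapsto v'$ of prime divisors is induced by an isomorphism $\psi:K\ins\to L\ins$, which is unique up to Frobenius twists.
\end{prop}

\begin{proof}
Call $t\in K$ \textsf{generic} if $k(t)$ is a curve subfield, and write $\varphi_t:=\varphi_{k(t)}$. We use the birational Bertini theorem \cite[Lemma~10.5.1]{FJ}: if $x,y\in K$ are algebraically independent and $dx\neq0$, then $x+cy$ is generic for almost all $c\in k$. In particular, the generic elements generate $K$.

\underbar{Step 1}. Let $t_1,t_2$ be generic and algebraically independent. We check the hypothesis of Lemma~\ref{affine} for $\varphi_{t_1},\varphi_{t_2}$. Choose a curve $\Delta\subset\mathbb A^2$ and a locally closed surface $Z$ in the smooth locus of $X$ such that $(t_1,t_2):Z\to\mathbb A^2\setminus\Delta$ is a finite radicial map followed by a finite \'etale one. Enlarge $\Delta$ so that $\varphi_{t_1}\times\varphi_{t_2}$ is defined outside it.

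For $\Gamma_g\not\subset\Delta$, take a component of the preimage of $\Gamma_g$ in $Z$, and a prime $(d-1)$-divisor $v$ with this center and the same residue field. The ramification indices of $C_v$ over $\Gamma_g\setminus\Delta$ are prime to $\ell$. So if $P\in C_v(k)$ maps to $(a_1,a_2)\in\Gamma_g\setminus\Delta$, then its chamber has an element lying over both $a_1$ and $a_2$. By Proposition~\ref{pencils},~2), the chamber of $\varphi_v(P)$ has an element lying over both $\varphi_{t_1}(a_1)$ and $\varphi_{t_2}(a_2)$. Hence $v'$ is trivial on both fields $k(t_i)'$, and the map from $C_{v'}$ to the product of their curves sends $\varphi_v(P)$ to $(\varphi_{t_1}(a_1),\varphi_{t_2}(a_2))$. Since $\varphi_v$ is bijective, the hypothesis follows.

Any two generic elements are both algebraically independent of a third. So there is a single $\iota:k\to l$ such that every $\varphi_t$ has a coordinate $(\iota,t')$, with $t'\in L\ins$.

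\underbar{Step 2}. For generic $t_1,\dots,t_n$ and a polynomial $G$ over $k$ we show that
\[
G(t_1,\dots,t_n)=0\iff G^\iota(t_1',\dots,t'_n)=0.
\]
Let $y\in Y(l)$ be a general point, and $v'$ the exceptional divisor of its blow-up. The maps from $Y$ to the curves of the $k(t_i)'$ are smooth at $y$, so the generator of $T_{v'}$ lies over the images of $y$. Therefore $v(t_i-a_i)>0$, where $\iota(a_i)=t_i'(y)$. If $G(t_1,\dots,t_n)=0$, then $G(a_1,\dots,a_n)=0$, so $G^\iota(t_1',\dots,t_n')$ vanishes at $y$. This proves one implication. The other follows in the same way from a general point of $X$.

Thus $\iota$ and $t\mapsto t'$ define an embedding $\psi:K\ins\to L\ins$. If $s\in L$ is generic, then $l(s)=F'$ for some $F$, and Step~1 applied to $\Phi^{-1}$ shows that $F=k(t)$. So $s\in l(t')\ins$, and $\psi$ is onto.

\underbar{Step 3}. Identify the two fields by $\psi$. By Proposition~\ref{pencils},~1), the prime divisors $v$ and $v'$ are trivial on the same fields $k(t)$ with $t$ generic. Suppose that $v\neq v'$. Choose $x\in K$ with $v(x)=1$ and with nonconstant residue at $v'$. Choose $y$ algebraically independent of $x$ with $v(y),v'(y)>0$. For a generic element $t=x+cy$, the valuation $v'$ is trivial on $k(t)$ and $v$ is not. Hence $v=v'$.

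Finally, if $\psi$ is any isomorphism inducing $v\mapsto v'$, then $(\psi|_k,\psi(t))$ is a coordinate for $\varphi_t$ for all generic $t$. This gives the uniqueness.
\end{proof}

We also need the following consequence of Lemma~\ref{affine}, valid in all characteristics. It is a variant of a rigidity property of Zariski geometries, compare \cite{HZ}.

\begin{lem}\label{zariski}
Let $C$, $C'$ be smooth projective curves over $k$, $l$. Let $\varphi:C(k)\to C'(l)$ be a bijection such that $\varphi\times\varphi$ is a Zariski homeomorphism. Then $C$ and $C'$ have the same genus.
\end{lem}

\begin{proof}
Let $t\in k(C)\setminus k$. The image of $\{t(P)=t(Q)\}$ is a closed equivalence relation on $C'$ with finite classes. Sending a general point to its class is a constructible map to a symmetric power of $C'$. So almost all classes are fibers of a finite map $C'\to C_t$ to a smooth curve, and $\varphi$ induces an almost bijection $\varphi_t:k\to C_t(l)$.

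For two such functions, the image in $C_{t_1}\times C_{t_2}$ of the curve $\{t_2(Q)=g\,t_1(P)\}$ is closed of pure dimension one. Up to a finite set it is the graph of an almost bijection, so it is irreducible. Hence Lemma~\ref{affine} applies. We get one $\iota$, and elements $t'\in l(C')\ins$ with $t'\circ\varphi=\iota\circ t$ almost everywhere. Then $\iota$ and $t\mapsto t'$ define a field embedding whose image separates almost all points of $C'$. So $k(C)\ins\cong l(C')\ins$, and the genera agree.
\end{proof}

\sub{F}{Recovering the genus}

Let $C$ be a smooth projective curve over $k$. Every sum $\sum_Pc_P\ord_P$ with $c_P\in\F_\ell$ converges in $\Pi_{k(C)}$. Since $\Pic^0(C)$ is divisible, the sum vanishes if and only if $c_P$ is constant. We call $B\subseteq C(k)$ a \textsf{ball} if
\[
\sigma_B:=\textstyle\sum_{P\in B}\ord_P\ \in\ \In(k(C)).
\]
We then set $\nu_B:=v_{\sigma_B}$ and $u_B:=\nu_B|_k$, and write $1_B$ for the characteristic function. The balls form a closed subset of $\{0,1\}^{C(k)}$.

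\begin{lem}\label{ballsok}
If $\Phi$ preserves $\Inq$, then each $\varphi_v$ induces a bijection on balls.
\end{lem}

\begin{proof}
By Lemma~\ref{dense} and Proposition~\ref{recipe}, $\Phi$ preserves the chambers and $\Ind$. View $\Pi_{Kv}=Z_v/T_v$ inside $\Pi_K/T_v$. The chambers containing $T_v$ belong to refinements of $v$, and the union of their images is $\In(Kv)$. Hence $\Pi_K/T_v\to\Pi_L/T_{v'}$ maps $\In(Kv)$ onto $\In(Lv')$. It maps $\ord_P$ to $c_P\ord_{\varphi_v(P)}$ with $c_P\ne0$, and $c_P$ is constant because $\sum_P\ord_P=0$.
\end{proof}

\begin{fact}\label{disc}
Let $u$ be a valuation of $k$. Consider a model of $k(C)$ over $\cO_u$, and a closed point $x$ of its special fiber at which it is smooth. Let $]x[\,\subset C(k)$ be the \textsf{residue class} of points specializing to $x$. Each $P\in\,]x[$ has a local equation $\pi_P\in\cO_x$, which reduces to a uniformizer of the special fiber. Every $f\in k(C)^\times$ lies in $k^\times(1+\m_x)\prod_{P\in]x[}\pi_P^{\ord_Pf}$. Therefore:
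\begin{itemize}[leftmargin=30pt]
\item[a)] $]x[$ is a ball. Its valuation is the constant reduction along the special fiber composed with $\ord_x$. In particular, $u_{]x[}=u$.
\item[b)] If $B$ is a ball and $\nu_B$ is positive on $\m_x$, then $\sigma_B=\sum_{P\in]x[}\sigma_B(\pi_P)\ord_P$. So $1_B$ is constant outside $]x[$.
\end{itemize}
\end{fact}

Fix distinct points $P_0,P_1,P_2\in C(k)$. Let $\cB$ be the compact set of balls containing $P_0$ but neither $P_1$ nor $P_2$, ordered by inclusion. Fix a finitely generated ring $R\subset k$ over which $C$ has a smooth projective model with the $P_i$ as disjoint sections. Call a valuation $u$ of $k$ \textsf{good} if $R\subseteq\cO_u$, and \textsf{closed} if $ku$ is algebraic over a finite field. Every good valuation has a good closed refinement. For good $u$, the residue classes of this model are the \textsf{$u$-classes}, and $B_u\in\cB$ denotes the $u$-class of $P_0$.

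\begin{lem}\label{key}
Let $u$ be good and closed, and let $B$ be a ball such that $1_B$ is constant on some $u$-class. Then $1_B$ is constant outside some $(u\wedge u_B)$-class. In particular, $B_u$ is maximal in $\cB$.
\end{lem}

\begin{proof}
We may assume that $\sigma_B\neq0$ and, passing to the complement, that $B$ is disjoint from the $u$-class of a point $Q$. The ring $\cO_{\nu_B}\cO_u$ defines a coarsening $\nu^*\leq\nu_B$, which restricts to $u\wedge u_B$. If its center on the model is a closed point of the special fiber, we are done by Fact~\ref{disc},~b).

Otherwise $\nu^*$ is the constant reduction, and its value group is divisible. Then $\nu^*\neq\nu_B$, so $u_B$ is not a coarsening of $u$. As $u$ is closed, the two are incomparable, and there is a $c\in k$ with $u(c)>0>u_B(c)$. Choose a function $t$, regular outside $Q$, with $\sigma_B(t)\neq0$. Scale it to be a unit for the constant reduction at $u$. Then $u(t(P))\geq0$ for all $P\in B$. Also $\nu^*(t)=0$, so there is a $b\in\cO_u$ with $\nu_B(bt)\leq0$. Now $1+cbt$ has no zero or pole in $B$. But $\nu_B(cbt)<0$ gives $\sigma_B(1+cbt)=\sigma_B(t)\neq0$, a contradiction.
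\end{proof}

\begin{lem}\label{small}
There is a finite set $S\subset C(k)\setminus\{P_0\}$ such that every maximal $B\in\cB$ disjoint from $S$ equals $B_u$ for a good closed $u$.
\end{lem}

\begin{proof}
If $B$ is maximal and $u_B$ is good, then Fact~\ref{disc},~b) gives $B\subseteq B_{u_B}\subseteq B_u$ for a good closed refinement $u$ of $u_B$. So $B=B_u$. Hence, given $c\in k^\times$, it suffices to find $S$ which forces $u_B(c)\leq0$, and to apply this to the inverses of generators of $R$.

Choose generators $t,z$ of $k(C)$ vanishing at $P_0$, with $t(P_1)=t(P_2)=1$, whose irreducible relation has the form $q(t,z)=z+(\text{terms of degree}\geq2)$. For instance, let $t$ have a simple zero at $P_0$, and let $z$ have a double zero at $P_0$ and the value $1$ at the other zeros of $t$. Let $N$ be the set of inverses of the nonzero coefficients of $q$. By Lemma~\ref{basic},~2) applied to $\ord_{P_0}$, there is a finite $S$ such that $\nu_B$ is positive on $t/\rho$ and $z/\rho$ for all $\rho\in N$ and all $B\in\cB$ disjoint from $S$. Add to $S$ the points at which $t$ takes a value in $cN$.

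Let $B$ be maximal and disjoint from $S$, and let $\rho\in N$ have the largest $u_B$-value. Then $q(\rho T,\rho Z)/\rho$ defines a model over $\cO_{u_B}$ which is smooth at the origin $x$ of the special fiber, and $]x[\,\in\cB$. By Fact~\ref{disc},~b) and maximality, $B=\,]x[$. If $u_B(c)>0$, Hensel's lemma gives a point of $]x[$ with $t=c\rho$. This point lies in $S$, a contradiction.
\end{proof}

\begin{prop}\label{genus}
Let $\dim(k)>1$, and let $C$, $C'$ be smooth projective curves over $k$, $l$. If a bijection $\varphi:C(k)\to C'(l)$ induces a bijection on balls, then $C$ and $C'$ have the same genus.
\end{prop}

\begin{proof}
We use primes for the objects attached to $C'$ and the points $\varphi(P_i)$. The idea is to specialize both curves to constant curves over the algebraic closure of a global function field.

\underbar{Step 1}. Take $S'$ as in Lemma~\ref{small}. By spreading out, there is a good closed $u_0$ with $B_{u_0}$ disjoint from $\varphi^{-1}(S')$. By Lemmas~\ref{key} and~\ref{small}, $\varphi(B_{u_0})=B'_{u_0'}$ with $u_0'$ good and closed. Let $\xi\in\Spec R$ and $\xi'\in\Spec R'$ be the centers of $u_0$ and $u_0'$. They have finite residue fields. So being centered at $\xi$ means being positive on finitely many elements: generators of $\m_\xi$, and $r^{|\kappa(\xi)|}-r$ for generators $r$ of $R$. Hence the condition that $u_B$ is centered at $\xi$ and $u_{\varphi(B)}$ at $\xi'$ is open on $\cB$. Since $B_{u_0}$ is maximal and $\cB$ is compact, there is a finite $A\subset B_{u_0}$ such that this condition holds for all $B\in\cB$ containing $A$.

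\underbar{Step 2}. Let $B\in\cB$ contain $A$. As in the proof of Lemma~\ref{small}, every maximal element above $B$ is a $B_u$ with $u$ good and closed. By Lemma~\ref{key},
\[
B\subseteq B_{u\wedge u_B}\subseteq B_u.
\]
If $B=B_{\tilde u}$, this forces $\tilde u\leq u$. So the maximal elements above $B_{\tilde u}$ correspond to the closed refinements of $\tilde u$. Their intersection is $B_{\tilde u}$, and the union of their valuation rings is $\cO_{\tilde u}$. Conversely, if $B$ is an intersection of maximal elements $B_u$, then it is the intersection of the chain of the $B_{u\wedge u_B}$. Hence $B=B_{\tilde u}$, where $\cO_{\tilde u}$ is the union of the rings $\cO_{u\wedge u_B}$.

Thus $u\mapsto B_u$ is an order isomorphism from the good valuations with $A\subseteq B_u$ onto those elements of $\cB$ which contain $A$ and are intersections of maximal elements. The same holds for $C'$ and $\varphi(A)$. We obtain an order isomorphism $u\mapsto u'$, defined by $\varphi(B_u)=B'_{u'}$.

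If $u$ is closed, then $\varphi$ maps the $u$-classes onto the $u'$-classes. Indeed, the image of a class other than $B_u$ is a nonempty ball which is disjoint from $B'_{u'}$ and is not its complement. By Lemma~\ref{key} it lies in one $u'$-class, and the same holds for $\varphi^{-1}$.

\underbar{Step 3}. Since $\dim(k)>1$, there is a finitely generated ring $R\subseteq R_1\subset\cO_{u_0}$ of dimension $\geq2$ over which the points of $A$ are sections. Blow up the center of $u_0$ on $\Spec R_1$, take the valuation of an exceptional divisor, and prolong and refine it. This gives a valuation $u_1$ of $k$ with the same center such that $ku_1$ has transcendence degree one over $\kappa:=\overline\F_p\subset ku_1$. Then $A\subseteq B_{u_1}$. The valuation $u_1$ is not closed, but all its proper refinements are. So the same holds for $u_1'$, and $lu_1'$ has transcendence degree one over the algebraic closure $\kappa'$ of its finite prime field.

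As $u_1$ is centered at $\xi$, the reduction of $C$ at $u_1$ is the base change of a curve $\bar C$ over $\kappa$, of the same genus as $C$. Define $\bar C'$ over $\kappa'$ in the same way. Let $u$ run through the proper refinements of $u_1$, and let $Q(u)\in\bar C(\kappa)$ be the reduction of $Q\in C(k)$ at $u$. By Step~2,
\[
Q_1(u)=Q_2(u)\iff\varphi(Q_1)(u')=\varphi(Q_2)(u').
\]
The reduction map $C(k)\to\bar C(ku_1)$ is surjective. The function $u\mapsto Q(u)$ is constant if $Q$ reduces into $\bar C(\kappa)$, and is surjective otherwise. So it is constant exactly when $Q(u)=P_0(u)$ holds for all $u$ or for none. This condition is preserved by $\varphi$. Hence there is a bijection $\bar\varphi:\bar C(\kappa)\to\bar C'(\kappa')$ with $\bar\varphi(Q(u))=\varphi(Q)(u')$ for all $Q$ and $u$.

As $Q_1,Q_2$ vary, the images of the maps $u\mapsto(Q_1(u),Q_2(u))$ are exactly the points and the irreducible closed curves of $\bar C\times\bar C$. The same holds for $\bar C'$. So $\bar\varphi\times\bar\varphi$ is a homeomorphism, and Lemma~\ref{zariski} applies.
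\end{proof}

\sub{G}{Concluding the proof of Theorem~\ref{main}}

Let $\Lambda$ be arbitrary again. The group $K^\times/k^\times$ is free abelian, and so are $vK/vk$ and $K^\times/k^\times(1+\m_v)$ for the valuations in the theorem. So $\Pi_K$, $T_v$ and $Z_v$ reduce onto their mod $\ell$ versions, and the reduction of $\Phi$ inherits the hypotheses. If $\Phi$ preserves $\Inq$ or $\Ind$, then it permutes the corresponding groups $T_v$, because an element of $T_v$ is a generator if and only if it is nonzero mod $\ell$. This permutation can be read off mod $\ell$. So assertion 1) follows from Lemma~\ref{dense} and Proposition~\ref{recipe}.

To 2): In all three cases the reduction of $\Phi$ is bounded by Lemma~\ref{hurwitz}. In case i) the genera agree by Lemma~\ref{ballsok} and Proposition~\ref{genus}. In case iii) they agree because, mod $\ell$, twice the genus of $C_v$ is the codimension in $Z_v$ of the closed span of the $k$-chambers containing $T_v$. By Proposition~\ref{field} we may therefore identify $L\ins$ with $K\ins$ so that $\Phi(v)=\epsilon_v\cdot v$, with $\epsilon_v\in\Lambda^\times$, for all normalized prime divisors $v\in\Pi_K$.

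We show that $\epsilon_v$ is constant in each finite quotient $\Z/N$ of $\Lambda$. Let $D$ be a prime Weil divisor on a projective normal model. Choose $f$ with $\ord_Df=1$, and $g\in K^\times$ with $\Phi(\sigma)(f)\equiv\sigma(g)$ mod $N$ for all $\sigma$. Let $D'$ cross $D$ transversally at a smooth point which lies on no other component of $\dv(f)$ or $\dv(g)$. For $b\geq1$, let $v_b$ be the monomial prime divisor with weights $(1,b)$ on $(D,D')$, centered on the component of $D\cap D'$ through that point. Then $v_b(f)=1$ and $v_b(g)=\ord_Dg$, so $\epsilon_{v_b}\equiv\epsilon_D$. For every $h\in K^\times$ one has $v_{b+1}(h)-v_b(h)=\ord_{D'}h$ for large $b$. So $v_{b+1}-v_b\to\ord_{D'}$, and $\epsilon_{D'}\equiv\epsilon_D$. Any two prime divisors lie on a common model, and a general hyperplane section serves as $D'$ for both. Hence $\Phi$ is a scalar $\epsilon$ on $T_K$, and $\Phi$ is geometric.

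Finally, consider case iii). The group $\Pi_K/(T_K+\ell\,\Pi_K)$ is finite. By Bertini's theorem, a general complete intersection curve stays irreducible in the corresponding cover. So its prime $(d-1)$-divisor $v$ satisfies $Z_v+T_K=\Pi_K$, by Nakayama's lemma. Hence the image of $\Phi-\epsilon$ lies in $Z_v$. For two independent such valuations one has $Z_v\cap Z_w=0$, so $\Phi=\epsilon$. \qed

\section{Proof of Theorem~\ref{counter}}

It suffices to treat $\Lambda=\Z_\ell$. We construct $\Phi$ by a back-and-forth argument, in the spirit of the homeomorphisms between surfaces found by \textsc{Wiegand--Krauter}~\cite{WK}. Below, $n$ and $N$, with or without primes, denote powers of $\ell$ greater than $1$.

\sub{A}{Configurations and matchings}

A \textsf{configuration} for $K$ consists of a smooth projective model $X$ and a reduced divisor $D$ with simple normal crossings. Some components of $D$ are \textsf{marked}, and the others are arranged in disjoint strings. A \textsf{string} is a sequence $D_0,\dots,D_{r+1}$ such that:
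\begin{itemize}[leftmargin=25pt]
\item[-] $D_0$ is marked, and $D_1,\dots,D_r$ are unmarked.
\item[-] $D_{r+1}$ is either a marked component other than $D_0$, or is empty. The string is then called an \textsf{edge}, respectively a \textsf{tail}.
\item[-] Each unmarked $D_j$ meets each of its nonempty neighbors in one point, and meets no other component of $D$.
\end{itemize}
We allow $r=0$. Thus a crossing of two marked components is an edge, and any smooth point of $D$ on a marked component may be regarded as a trivial tail.

To a string attach vectors $w_0,\dots,w_{r+1}\in\Z_\ell^2$ with
\[
\det(w_0,w_1)=1,\qquad w_{j-1}+D_j^2\,w_j+w_{j+1}=0\quad(1\leq j\leq r).
\]
Its \textsf{determinant} is $\det(w_0,w_{r+1})=\det(-D_i\cdot D_j)_{1\leq i,j\leq r}$. The configuration has \textsf{level $N$} if all determinants are $\equiv1$ mod $N$. In that case write $w_j=a_jw_0+b_jw_{r+1}$, and call $(a_j,b_j)$ the \textsf{position} of $D_j$.

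The lattice $\cP:=\Pic(X)\otimes\Z_\ell$ is unimodular, and so is the orthogonal complement $\cP_0$ of the unmarked components. For a marked component $D_i$, let $\delta_i\in\cP_0$ be its orthogonal projection. Explicitly, $\delta_i=D_i+\sum a_jD_j$, where $D_j$ runs through the unmarked members of all strings, oriented to start at $D_i$. For $i\neq i'$, the product $\delta_i\cdot\delta_{i'}$ is the sum of the inverses of the determinants of the edges joining $D_i$ and $D_{i'}$.

Let $V_N\subset K^\times/N$ be the group of classes whose divisor mod $N$ is supported on $D$. Since $\Pic(X)$ is free, the orders $x_i$ along the marked components identify $V_N$ with the \textsf{relation module}
\[
\big\{(x_i)\bmod N\ \big|\ \textstyle\sum x_i\delta_i\equiv0\bmod N\big\}.
\]
The order along a member of a string is $a_jx_0+b_jx_{r+1}$, where $x_{r+1}=0$ for a tail.

Blowing up $D_j\cap D_{j+1}$, or a general point of the last nonempty member of a tail, inserts an unmarked component with vector $w_j+w_{j+1}$. This changes neither the determinant, nor the other positions, nor the $\delta_i$. By repeating it, we can insert at any place of a string a component whose position is any prescribed primitive vector modulo any power of $\ell$. It follows that the image of $\Ind(K)$ in $\Hom(V_N,\Z/N)$ is the union of $0$, the groups $\langle x_i\rangle$, and the groups $\langle x_i,x_{i'}\rangle$ for $i,i'$ joined by an edge.

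\begin{definition}
An \textsf{$N$-matching} consists of level $N$ configurations $(X,D)$ for $K$ and $(Y,D')$ for $L$, and an isomorphism of their graphs of marked components and edges, such that $\delta_i^2\equiv\delta_i'^2$ mod $N$ and the two relation modules coincide. Tails are disregarded.
\end{definition}

An $N$-matching gives isomorphisms $\theta_n:V_n\to V'_n$ for all $n\mid N$. They are compatible with reduction, and their duals match the images of $\Ind(K)$ and $\Ind(L)$.

\sub{B}{Modifying a matching}

The following moves turn an $N$-matching into an $N$-matching.

\vskip3pt\noindent
1) {\it Blowing up.} On one side, blow up inside a string as above, or blow up a point outside $D$ without adding the exceptional curve to $D$. This preserves $\theta_N$. The second operation adds an orthogonal summand $\langle-1\rangle$ to $\cP_0$. Every element of $\Z_\ell$ is a sum of four squares. So in this way we can create \textsf{fresh vectors}, orthogonal to all earlier classes, with any prescribed Gram matrix.

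\vskip3pt\noindent
2) {\it Marking.} Mark some members of a string, in such a way that the resulting strings have determinant $\equiv1$ mod $N$. For instance, mark all of them. On the other side, take the corresponding edge, or a trivial tail. Insert components with the same positions mod $N$, in the same order, and mark them.

The new determinants and relation modules agree mod $N$, and $\theta_N$ is preserved. The squares agree as well. Indeed, if $w_-,w,w_+$ belong to consecutive marked members or ends of the old string, then $w_-+\delta^2w+w_+\equiv0$ mod $N$ for the middle one. At the old end $D_0$, the square decreases by $a$ mod $N$, where $(a,b)$ is the position of the nearest newly marked member. The other end is symmetric.

\vskip3pt\noindent
3) {\it Cutting.} An \textsf{$n$-cut} at a smooth point of $D$, lying on the component $D_i$, consists of $n$ successive blow-ups at that point of the strict transform of $D_i$. Let $E_1,\dots,E_n$ be the exceptional curves. Add $E_1,\dots,E_{n-1}$ to $D$ as marked components, but omit $E_n$. In the standard basis, $D_i$ is replaced by $D_i-e_1-\dots-e_n$, and $E_j=e_j-e_{j+1}$ for $j<n$. So the new relations are the old ones with $nx_i=0$, extended by $x_{E_j}=jx_i$.

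For $n\mid N$ we may make $n$-cuts on corresponding marked components. This preserves $\theta_n$. We may also make an $N$-cut on any component on one side. We answer it by an $N$-cut on the corresponding marked component, or on an inserted component with the same position mod $N$. Self-intersections change by multiples of $N$, and $\theta_N$ is preserved.

\vskip3pt
The source of the flexibility is that, up to cuts, any class is represented by a curve meeting $D'$ in a prescribed way.

\begin{lem}\label{realize}
Let $D'\subset Y$ have simple normal crossings. Let $\xi\in\Pic(Y)\otimes\Z_\ell$, and let $m_i\geq0$ be integers with $\xi\cdot D_i'\equiv m_i$ mod $N^2$ for all components $D_i'$. Then there is an irreducible curve $C\subset Y$ of class $\equiv\xi$ mod $N^2$ with the following property. After finitely many $N$-cuts, its strict transform is smooth, has class $\equiv\xi$ mod $N$, and meets the new divisor only in $m_i$ transversal points on each $D_i'$.
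\end{lem}

\begin{proof}
Choose a line bundle $\cL$ of class $\equiv\xi$ mod $N^2$. On the thickened curve $ND'$, choose an effective Cartier divisor $R$, with equation $\rho$, which cuts out $m_i$ distinct smooth points of $D'$ on $D_i'$. The group $\Pic^0(ND')$ is $\ell$-divisible, so $\cL|_{ND'}(-R)\cong\cM^{N^2}$ for some $\cM$. Twisting $\cL$ by the $N^2$-th power of a sufficiently ample bundle, we may assume that $\cM$ and $\cL(-ND')$ are very ample and that $H^1(Y,\cL(-ND'))=0$.

Let $y$ be a general section of $\cM$, and let $C$ be the zero locus of a general lift of $\rho\,y^{N^2}$ to $H^0(Y,\cL)$. By Bertini's theorem, $C$ is irreducible, and smooth outside $D'$. It is transversal to $D'$ along $R$. Its other points on $D'$ are the zeros of $y$. There it has an equation $\alpha y^{N^2}+\beta x^N$, where $x$ is a local equation of $D'$ and $\alpha,\beta$ are units.

Make an $N$-cut at each of these points. After $j$ blow-ups, the equation in the chart $x=x_jy^j$ is $\alpha y^{N(N-j)}+\beta x_j^N$. So the curve has multiplicity $N$ at each center. In the end it meets $E_N$ transversally in $N$ distinct points, and meets neither $D'$ nor the other $E_j$ there.
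\end{proof}

It is convenient to allow \textsf{formal components}. Such a component, marked or not, is a vector of $\Pic(Y)\otimes\Z_\ell$, together with prescribed numbers of intersection points with the other components. These numbers must be congruent mod $N^2$ to the intersection products. The definition of an $N$-matching involves only the graph and the classes mod $N$, so it makes sense with formal components on $Y$. By Lemma~\ref{realize} we can replace them by curves one at a time, pulling back the remaining formal classes and answering each cut on $X$. The result is a true $N$-matching.

\sub{C}{Raising the level}

\begin{prop}\label{raise}
Let $n^3\mid N\mid N'$ and $f\in K^\times$. For every $N$-matching there is an $N'$-matching with $f\in V_{N'}$ whose $\theta_n$ extends the given $\theta_n$.
\end{prop}

\begin{proof}
\underbar{Step 1}. By moves 1) and 2), we may assume that $D\cup\dv(f)$ has simple normal crossings and that all components of $D$ are marked. Make an $n$-cut at a general point of each marked component, on both sides. Now the relation module mod $N$ is killed by $n$. Hence the $\delta_i$ are linearly independent, and the saturation of their span in $\cP_0$ is
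\[
S=\big\{\tfrac1n\textstyle\sum x_i\delta_i\ \big|\ \sum x_i\delta_i\equiv0\bmod n\big\}.
\]
The same holds for the saturation $S'$ on $Y$.

\underbar{Step 2}. Set $N'':=n^2N'^2$. Pair each nontrivial tail with a general trivial tail on the other side. In each edge and each of these tails, say of determinant $\Delta$, insert and mark a component of position $\equiv(\Delta^{-1},\Delta^{-1})$ mod $N''$. These positions are all $\equiv(1,1)$ mod $N$, so this is move~2). The description of $S$ and $S'$ remains valid. Now all determinants are $\equiv1$ mod $N''$. Hence $\delta_i\cdot\delta_j\equiv\delta_i'\cdot\delta_j'$ mod $N''$ for $i\neq j$.

\underbar{Step 3}. We correct the squares by attaching formal tails on $Y$. Fix $i$, and write $\delta_i^2-\delta_i'^2=n^2\lambda$. Then $\lambda\in n\Z_\ell\subseteq2\Z_\ell$, so $\mu:=-\lambda/(2+n\lambda)$ lies in $\Z_\ell$. Blow up $2n$ times at a general point of $D_i'$, as for a cut. This gives a tail $D_i',E_{2n},\dots,E_1$. Replace $E_n$ and $E_{2n}$ by the formal unmarked components $E_n+\eta_1$ and $E_{2n}+\eta_2$, where $\eta_1,\eta_2$ are orthogonal fresh vectors with squares $-\lambda$ and $-\mu$.

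In the order $E_1,\dots,E_{2n}$, the negated Gram matrix $A$ of the tail is tridiagonal. Its off-diagonal entries are $-1$, and its diagonal entries are $2$, except for $2+\lambda$ in place $n$ and $1+\mu$ in place $2n$. Thus
\[
\det A=1+n\lambda+2n\mu+n^2\lambda\mu=1.
\]
The coefficients $c_1,\dots,c_{2n}$ of the tail in the new $\delta_i'$ form the last column of $A^{-1}$. So $c_{2n}=2n+n^2\lambda$, and $\delta_i'^2$ changes by $-2n+c_{2n}=n^2\lambda$. Further, $c_j\equiv j$ mod $n$, since $(1,\dots,2n)$ solves the same linear system mod $n$. Hence $\delta_i'$ changes by $n$ times a vector orthogonal to all earlier classes.

Do this for all $i$. The relations mod $n$ among the $\delta_i'$ are unchanged, and no new relations mod $N$ arise. So the description of $S'$ still holds. The Gram matrices of the $\delta_i$ and the $\delta_i'$ now agree mod $N''$. Thus $\delta_i\mapsto\delta_i'$ defines an isomorphism $\psi:S\to S'$ which preserves products mod $N'^2$.

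\underbar{Step 4}. Complete a basis of $S$ to a basis of $\cP_0$. Since $S'$ is a direct summand of the unimodular lattice $\cP_0'$, we can choose images of the additional basis vectors which have the required products with $S'$. Their mutual products can be corrected by adding fresh vectors. So $\psi$ extends to a map $\cP_0\to\cP_0'$ which preserves products mod $N'^2$. It is injective mod $N'$, because $\cP_0$ is unimodular.

Let $C_1,\dots,C_s$ be the components of $\dv(f)$ on the present $X$ which are not in $D$. Together with $D$ they have simple normal crossings, and they meet no unmarked component, so their classes lie in $\cP_0$. Add them to $D$ as marked components. Add the $\psi(C_j)$ to $D'$ as formal marked components, with the same intersection pattern. This is an $N'$-matching with formal components, and $f\in V_{N'}$. Replace the formal components by curves, using Lemma~\ref{realize}.

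The elements of the original groups $V_n$ and $V_n'$ have order $\equiv0$ mod $n$ along all curves omitted or added in Steps 3 and 4, other than the exceptional curves kept in the divisors. Their orders along the remaining marked components are given by the same rules on both sides. So the new $\theta_n$ extends the old one.
\end{proof}

\sub{D}{Concluding the proof of Theorem~\ref{counter}}

Set $n_j:=\ell^j$. The two copies of $\PP^2$ with empty divisors form an $n_1^3$-matching. List the elements of the countable sets $K^\times$ and $L^\times$ in one sequence, each infinitely often. Apply Proposition~\ref{raise} to the $j$-th term, exchanging the two sides if it lies in $L^\times$, to pass from an $n_j^3$-matching to an $n_{j+1}^3$-matching.

In the limit we get compatible isomorphisms $K^\times/n\to L^\times/n$ for all $n$, hence an isomorphism $\Phi:\Pi_K\to\Pi_L$. It matches the images of $\Ind(K)$ and $\Ind(L)$ in a cofinal system of finite quotients. So it matches their closures.

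Let $v\mapsto v'$ be the bijections given by Lemma~\ref{flags} for the reduction of $\Phi$ mod $\ell$. Let $w$ be a prime $2$-divisor. By Lemma~\ref{basic}, $\Phi(T_w)\subseteq T_{w^*}$ for some $w^*$ trivial on $l$. Reducing mod $\ell$ gives $w'\leq w^*$, hence $w^*=w'$. By symmetry, $\Phi(T_w)=T_{w'}$. For a prime divisor $v$, the group $T_v$ is the intersection of two such groups $T_w$. So $\Phi(T_v)=T_{v'}$, and $\Phi(\Ind(K))=\Ind(L)$. \qed

\end{document}
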